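\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\side}{\operatorname{side}}
\newcommand{\err}{\mathrm{err}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\title{Geometric Transversality for Entire Curves\\ in Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geometric constructions of Gromov-Witten invariants rely on the fact that holomorphic curves of negative expected dimension disappear under a generic perturbation. The usual proof treats one genus and one homology class at a time, and says nothing about curves of infinite area.

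This article proves the corresponding statement for entire curves in real dimension four. If the canonical class of a closed symplectic four-manifold is a positive multiple of the symplectic class, then an open and dense set of tame, or of compatible, almost complex structures admits no nonconstant holomorphic map from $\C$. This is a generic almost complex counterpart of the Green-Griffiths-Lang conjecture for surfaces with ample canonical bundle.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a closed symplectic manifold $(X,\omega)$ and a tame almost complex structure $J$, one would like to know which Riemann surfaces admit nonconstant holomorphic maps to $X$. Gromov-Witten theory provides existence results. Its geometric construction by Cieliebak and Mohnke \cite{CM}, taken to higher genus by Gerstenberger \cite{Ger} and by Ionel and Parker \cite{IP}, starts from a non-existence result. A Donaldson hypersurface \cite{Don} of large degree has very negative first Chern class. Curves of a given genus in it therefore have negative expected dimension, and the Sard-Smale theorem removes them.

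This argument gives an open and dense set of structures for each energy bound, but only a residual set for all energies together. Spheres of growing area could return under arbitrarily small perturbations. After rescaling they would converge to an \emph{entire curve}, that is, a nonconstant holomorphic map $\C\to X$. The complete form of the non-existence statement is therefore that a generic $J$ has no entire curves at all. Such a $J$ is called \emph{hyperbolic}. By the almost complex version \cite{KO} of Brody's theorem \cite{Bro}, this is equivalent to Kobayashi hyperbolicity and to the absence of entire curves with bounded derivative, and it is an open condition. See \cite{Kob} for the surrounding circle of problems. Density is the difficulty, because entire curves are not the solutions of a Fredholm problem.

For a closed manifold $X$, let $\J_+(X)$ be the space of smooth almost complex structures $J$ that are tamed by some closed $2$-form representing the canonical class $-c_1(X,J)$. Let $\J_\omega(X)$ be the space of structures compatible with a symplectic form $\omega$. Both carry the $C^\infty$-topology.

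\begin{theorem}\label{main}
Let $X$ be a closed four-manifold. The hyperbolic structures form an open and dense subset
\begin{enumerate}[a)]
\item of $\J_+(X)$;
\item of $\J_+(X)\cap\J_\omega(X)$, for every symplectic form $\omega$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\begin{enumerate}[a)]
\item If $(X,\omega)$ is a closed symplectic four-manifold and $c_1(X)$ is a negative multiple of $[\omega]$, then hyperbolic structures are open and dense among the $\omega$-tame structures and among the $\omega$-compatible ones.
\item Let $Y$ be a symplectic hypersurface dual to $D[\omega]$ in a closed symplectic six-manifold whose first Chern class is represented by the form $\alpha$. Then hyperbolic structures are open and dense among the compatible structures on $Y$ that are tamed by $D\omega-\alpha$.
\item The complex structure of every smooth projective surface with ample canonical bundle is a $C^\infty$-limit of hyperbolic structures compatible with any given K\"ahler form.
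\end{enumerate}
\end{corollary}

All three are special cases of the theorem; for b) use the adjunction formula. For large $D$, part b) covers the structures on a Donaldson hypersurface used in \cite{CM,Ger}. In dimension six, their requirement that $Y$ contain no spheres of energy at most $E$ can thus be met for all $E$ at once, on an open and dense set.

Positivity of the canonical class cannot be relaxed to vanishing: every structure taming the standard torus has an entire curve \cite{Ban}. Hyperbolicity was known in special situations, such as complements of five $J$-lines in $\C P^2$ \cite{Duv} and hypersurfaces constructed by asymptotic methods \cite{Moh}. For projective surfaces of general type, Guo, Hou and Xie \cite{GHXb} recently proved the Green-Griffiths-Lang conjecture, following McQuillan \cite{McQ}. Their theorem concerns every integrable structure, and uses jet differentials and algebraic foliations. By openness it gives hyperbolic structures near a projective surface without rational or elliptic curves. Theorem \ref{main} concerns generic structures, and needs no integrable structure nearby, nor any on $X$.

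The closest work in method is \cite{GHXa}, on the hyperbolicity of almost every projective hypersurface. There, discs are approximated by polynomial ones, a volume estimate gives first order variations of controlled growth, and a determinant leads to a contradiction, as in Clemens' argument for closed curves \cite{Cle}. The proof below shares this outline. It also draws on Yomdin's quantitative Sard theorem \cite{Yom} and on the use of random perturbations at many scales by Kaloshin and Hunt \cite{KH}.

The new difficulty is the following. A disc with Nevanlinna characteristic $T$ is described, up to an error $e^{-T}$, by about $T$ parameters. If $J$ is not integrable, the equations for these parameters have degree about $T$, so their solution set can have $T^{CT}$ components. On each component, negativity of $c_1$ determines some number $\Lambda$ of perturbation parameters up to $e^{-cT}$. But the disc may almost exactly cover a much smaller curve, and so $\Lambda$ can only be taken to be a large constant. The gain $e^{-c\Lambda T}$ does not make up for $T^{CT}$.

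The remedy is to gain at all scales. A large disc is assembled from smaller ones on about $\log T$ scales. We count the discs that are \emph{possible} on each scale for one fixed perturbation. The gains then multiply, even if many of the smaller discs have the same image, and their product is $T^{-c\Lambda T}$. For this to work, the number of components has to be replaced by a quantity that is multiplicative and does not grow when equations are added. We use a Monge-Amp\`ere mass.

Section \ref{S2} introduces the perturbations. Sections \ref{S3} and \ref{S4} describe discs by finitely many parameters, uniformly in the presence of bubbling. Section \ref{S5} treats the mass. Section \ref{S6} deduces Theorem \ref{main} from three propositions, which are proved in Section \ref{S7}. The dimension matters in Proposition \ref{obstruction}, which uses, like automatic transversality \cite{HLS}, that normal bundles have rank one. Nothing is claimed in higher dimensions.

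\section{Families of almost complex structures}\label{S2}

Let $\J$ be one of the two spaces in Theorem \ref{main}. Simple curves of genus $g$ in class $A$ have expected dimension $2g-2+2c_1(A)$, which is negative for $g\le1$. By the usual transversality theorem (\cite[Chapter 3]{MS}, with varying domain), a dense set of structures in $\J$ has no nonconstant spheres or tori. Fix such a structure $J_*$, and a closed form $\kappa$ that tames $J_*$ and represents $-c_1$.

Embed $X$ as a real analytic submanifold of some $\R^d$. In case b) we may take $\omega$ to be analytic, by approximation within its class and Moser's theorem. Analytic structures are dense in $\J$. Let $\U\subset\J$ be a small $C^{20}$-neighbourhood of $J_*$, uniformly tamed by $\kappa$.

The data of the proof are chosen in the order
\[
\varepsilon_0,\ \varepsilon;\quad M;\quad a,\ b_1,\ \beta;\quad b,\ \ell;\quad \Lambda;\quad \U;\quad J_0;\quad k_0.
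\]
The letters $C,c$ denote positive constants that depend on $J_*$, $\kappa$, the embedding, and those of the data before $\Lambda$ that have already been fixed. \emph{They never depend on $\Lambda$, $J_0$, $k_0$ or on a curve.} The integer $k_0$ is always taken sufficiently large. We write $B_R=B(0,R)$.

\subsection{Entire curves have large images}

\begin{lemma}\label{spread}
For every $A>0$ there are $R_0,t_0>0$ such that, after shrinking $\U$, the following holds. If $J\in\U$ and $f:B_{4R_0}\to X$ is $J$-holomorphic with $|df(0)|=1$ and $|df|\le2$, then for every $t\le t_0$ the set $f(B_{R_0})$ contains at least $At^{-2}$ points with mutual distances at least $t$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $R_0\to\infty$, $t\to0$ and $J\to J_*$. A subsequence converges in $C^1_{\mathrm{loc}}$ to an entire $J_*$-curve $f$. By \cite[Theorems A and B]{IS}, $f$ is the composition of a holomorphic surjection $\C\to S$ and a $J_*$-holomorphic map $S\to X$ which is an injective immersion off a countable set. The surface $S$ is not a sphere or a torus, so it is $\C$ or $\C^*$. Its area is infinite, since otherwise removal of singularities would give a sphere.

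Hence $f$ is an injective immersion on some compact set $Z\subset\C$ whose image has area greater than $4A$. All maps $f'$ that are $C^1$-close to $f$ embed a fixed neighbourhood of $Z$. For uniformly small $t$, the set $f'(Z)$ meets every ball of radius $t$ in area at most $4t^2$. A maximal $t$-separated subset of $f'(Z)$ then has at least $At^{-2}$ points, a contradiction.
\end{proof}

\subsection{Gaussian perturbations}

Fix a finite-dimensional normed space $\mathfrak h$ of analytic sections of $\operatorname{End}(TX)$ in case a), or of $\mathfrak{sp}(TX,\omega)$ in case b), that spans every fibre. Let $J_0\in\U$ be analytic and let $M\ge100$.

\begin{construction}
For $k\ge k_0$ put $T_k=M^k$ and $\delta_k=e^{-T_k/20}$. Let $I_k$ be the product of a $T_k^{-a}$-net in $X$ and a $T_k^{-3}$-net in the unit ball of $\mathfrak h$, both of polynomial size in $T_k$. Let
\[
p_k\in\bigl(100\delta_k\Z\cap[-e^{-T_k/40},e^{-T_k/40}]\bigr)^{I_k}.
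\]
Each coordinate has at least $e^{T_k/50}$ possible values. Put
\[
\gamma_x(v)=\exp\Bigl(-T_k^{2a}\sum_{l=1}^d(v_l-x_l)^2\Bigr),\qquad
H_k=\sum_{(x,H)\in I_k}p_{k,(x,H)}\,\gamma_xH .
\]
For $p=(p_k)_{k\ge k_0}$ define $J^{(k_0-1)}=J_0$, $J^{(k)}=e^{-H_k}J^{(k-1)}e^{H_k}$ and $J_p=\lim J^{(k)}$.
\end{construction}

As $k_0\to\infty$, $J_p\to J_0$ in $C^\infty$, uniformly in $p$. Moreover $J_p\in\U$ and
\begin{equation}\label{tail}
\|J_p-J^{(k-1)}\|_{C^{20}}\le e^{-T_k/50}.
\end{equation}
Let $X_\C\subset\C^d$ be the complexification of $X$. The structure $J^{(k)}$ extends holomorphically to the $T_k^{-a}$-neighbourhood of $X$ in $X_\C$, with ten derivatives bounded by $C$.

Let $\pi^\pm=\frac12(1\mp iJ)$ be the projections onto the eigenbundles $T^\pm$ of such a structure. Let $\mathrm{pr}$ be the holomorphic extension of the nearest point retraction onto $X$. Then $P(v)=\pi^-(\mathrm{pr}\,v)\circ d\,\mathrm{pr}(\mathrm{pr}\,v)$ is a projection matrix, defined for $v\in\C^d$ near $X$. Put
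\[
E(u)=(1-P(u))\dbar u+P(u)\partial u .
\]
For maps into $X_\C$ this equals $\pi^+\dbar u+\pi^-\partial u$. A map into $X$ is $J$-holomorphic if and only if $E(u)=0$.

\section{Bubbling and sample points}\label{S3}

From now on a \emph{curve} is a nonconstant $J$-holomorphic map $f:\C\to X$ with bounded derivative, where $J\in\U$. The measure $\mu=f^*\kappa$ is comparable to $|df|^2$. The characteristic of $f$ is
\[
s(w,r)=\int_0^r\mu(B(w,t))\frac{dt}t=\int\log^+\frac r{|\zeta-w|}\,d\mu(\zeta).
\]

Let $\varepsilon_0$ be small and let $\varepsilon$ be a small power of $1/2$. A dyadic square $Q\subset\C$ is \emph{heavy} if $\mu(Q)\ge\varepsilon_0$. It is \emph{essential} if it is heavy and none of its four children has the same value of $\lfloor\mu/\varepsilon_0\rfloor$. A square $Q$ contains at most $3\mu(Q)/\varepsilon_0$ essential squares: count separately those with no, one, or several heavy children. Descending through inessential squares shows that a heavy $Q$ contains a largest essential square $H$, and that
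\begin{equation}\label{hole}
\mu(Q\setminus H)<\varepsilon_0 .
\end{equation}
An essential square of side $h$ \emph{generates} the dyadic squares of side $\varepsilon^2h$ within distance $2h/\varepsilon$ of it. These are the \emph{sample squares}, and their centres are the \emph{sample points}. Their number is controlled by the area alone, however long the necks of $f$ are.

\begin{defn}
A dyadic square $Q$ is a \emph{patch of level $k$} if, after translating and rescaling it to $[-8,8]^2$, the following hold with $T=T_k$:
\begin{enumerate}[(P1)]
\item $s(w,1)\le M^2T$ for all $w\in Q$;
\item $s(w,1/64)\ge T$ for some $w$ with $|w|\le1/16$.
\end{enumerate}
\end{defn}

We always use this normalisation when working on a single patch. By (P1), $\mu(Q)\le CT$ and heavy squares in $Q$ have side at least $e^{-CT}$. So there are at most $CT^2$ of them. Put
\[
\rho(z)=\min\Bigl(\frac1T,\ \min_{H\subset Q\text{ heavy}}\bigl(\side(H)+\dist(z,H)\bigr)\Bigr).
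\]
This function is $1$-Lipschitz, and $\mu(B(z,\rho(z)/10))\le C\varepsilon_0$ for $z\in B_6$. The mean value inequality \cite[Lemma 4.3.1]{MS} and elliptic regularity give the last of the estimates
\begin{equation}\label{rho}
\rho\ge e^{-CT},\qquad \int_Q\rho^{-2}\le CT^3,\qquad |\nabla^lf|\le C\rho^{-l}\ \text{ on }B_6\quad(l\le7).
\end{equation}
Let $\Sigma$ be the set of centres of those sample squares in $Q$ that are generated by essential squares in $Q$. It has at most $CT$ elements. For a power of two $r\le1$ put $\Gamma_r=\varepsilon^2r\Z^2\cap B_6$.

\begin{lemma}\label{sampling}
For each $z\in B_5$ there are a point $z'\in\Sigma\cup\Gamma_r$ and a cutoff function $\chi$, supported in $B(z,r)$ and with $\chi(z)=\chi(z')=1$, such that the kernel $K(\zeta)=\frac1\pi\bigl(\frac1{z-\zeta}-\frac1{z'-\zeta}\bigr)$ satisfies
\[
\int|K|\,\bigl(|d\chi|+\chi|df|\bigr)\le C(\varepsilon+\sqrt{\varepsilon_0}),\qquad\int|K|\,\chi\rho^{-1}\le T^3 .
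\]
Here $C$ is independent of $\varepsilon$ and $\varepsilon_0$. The choices are measurable in $z$, and depend on $f$ only through the set of essential squares in $Q$.
\end{lemma}

\begin{proof}
Let $h$ be the minimum of $r$ and the sides of the essential squares $H\subset Q$ with $\dist(z,H)\le\side(H)/\varepsilon$. Every point of $B(z,\varepsilon h)$ is within $\varepsilon^2h$ of $\Sigma\cup\Gamma_r$. Cover $B(z,h/4)$ by four dyadic squares of side $h/2$, and let $H_i$ be the largest essential squares in them, where these exist. By \eqref{hole} and the choice of $h$,
\[
\mu\Bigl(B(z,h/4)\setminus\bigcup H_i\Bigr)<4\varepsilon_0,\qquad\side(H_i)<\varepsilon\dist(z,H_i).
\]
So we can choose $z'\in B(z,\varepsilon h)$ with $\dist(z',H_i)\ge\dist(z,H_i)/100$ for all $i$. Let $\chi$ vanish on the $H_i$ and outside $B(z,h/4)$, and equal $1$ on $B(z,h/8)$ outside the $\side(H_i)$-neighbourhoods of the $H_i$.

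We have $|K|\le C\varepsilon/h$ outside $B(z,h/8)$, and $|K|\le C/\dist(z,H_i)$ near $H_i$. This gives $\int|K||d\chi|\le C\varepsilon$.

To estimate $\int\chi|df|/|\zeta-z|$, use dyadic annuli around $z$. Each contributes at most $C$ times the square root of its energy on the support of $\chi$. Boundedly many of them meet an $H_i$. The others combine to boundedly many round annuli or discs of energy at most $C\varepsilon_0$. On these the energy decays geometrically away from the ends \cite[Lemma 4.7.3]{MS}. The sum is thus at most $C\sqrt{\varepsilon_0}$, and the same holds around $z'$.

The last estimate follows from \eqref{rho}, using the Cauchy-Schwarz inequality outside the discs of radius $\rho/2$ around $z$ and $z'$.
\end{proof}

Write $\Gamma(\eta,s)=\Gamma_r$, where $r$ is the largest power of two with $r\le\eta/\sqrt s$. This lattice has at most $Cs/\eta^2$ points.

\begin{defn}
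A \emph{configuration} consists of a curve $f$, a finite nonempty family of patches with assigned levels $k\ge k_0$, and an integer $m$, such that:
\begin{itemize}
\item all levels are congruent modulo $\ell$, and $2^m\ge T_k^b$ for each of them;
\item any two of the patches either have disjoint interiors, or one is strictly contained in the other and has smaller level.
\end{itemize}
We mark every heavy square and every essential square as such. We mark every sample square with $m$ and with the value $x^0$ of $f$ at its centre, rounded to $2^{-m}\Z^d$. We mark every patch of the family with its level $k$ and with the values of $f$ on $\Gamma(1,\sqrt{T_k})$, rounded to $T_k^{-b}\Z^d$. There are at most $e^{T_k}$ patch marks of level $k$.

The \emph{label} $\tau$ of a patch $Q$ of the family is the finite marked tree formed by the marked squares in $Q$ and their ancestors in $Q$, up to translation and scaling. Let $|\tau|$ be its number of vertices, $n(\tau)$ its number of sample squares, and $G(\tau)$ the sum of $T_k$ over its patches, including $Q$. The \emph{children} of $\tau$ are the labels of the maximal patches of the family strictly inside $Q$.
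\end{defn}

\section{Construction of finite-dimensional models}\label{S4}

Let $f$ be a $J_{p'}$-holomorphic curve with a patch of level $k$, and put $T=T_k$. Let $p$ agree with $p'$ in all levels below $k$. Select $\Lambda$ indices in $I_k$, and replace these coordinates of $p_k$ by a variable $q\in\C^\Lambda$. Let $E_q$ be the operator $E$ of the resulting structure $J^{(k+\ell-1)}$. For $|q|\le T^{-11a}$ the bounds on its derivatives persist.

Let $\|w\|_R$ be the $C^{4,1/2}$-norm on $B_R$ in which derivatives of order $l$ carry the weight $\rho^l$. Let $\|h\|'_R$ be the $C^{3,1/2}$-norm with weights $\rho^{l+1}$. H\"older quotients are taken over distances less than $\rho/2$. Vectors of sample values carry the maximum norm. The exponent $b_1>a$ is assumed large.

\subsection{The linear problem}

\begin{lemma}\label{linear}
Let $2\le R'<R\le5$ with $\eta=R-R'\ge T^{-1/3}$. Let $s\ge\log T$ and $\Gamma=\Gamma(\eta,s)$. If $\|u-f\|_R\le T^{-b_1}$ and $D_u$ is the linearisation of $E_q$ at $u$, there is a linear map $L_u$, holomorphic in $(u,q)$, with
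\begin{align*}
\|L_u(h,x,y)\|_{R'}&\le T^C\|h\|'_R+C|x|+C|y|,\\
\|w-L_u(D_uw,w|_\Sigma,w|_\Gamma)\|_{R'}&\le Ce^{-s}\|w\|_R .
\end{align*}
Only points of $\Sigma$ and $\Gamma$ in $B_R$ are used.
\end{lemma}

\begin{proof}
The components $w^+=(1-P(u))w$ and $w^-=P(u)w$ satisfy
\begin{equation}\label{split}
\dbar w^+=(1-P(u))D_uw+A^+w,\qquad\partial w^-=P(u)D_uw+A^-w,
\end{equation}
where $|A^\pm|\le C|du|\le C|df|+CT^{-b_1}\rho^{-1}$. Choose $\varphi\le0$ with $\varphi=0$ on $B_{R'+\eta/4}$, $\varphi=-s$ outside $B_{R'+\eta/2}$, and $|\nabla^2\varphi|\le Cs/\eta^2$.

For $z\in B_{R'+\eta/2}$ take $z',\chi,K$ from Lemma \ref{sampling}. There is a complex affine function $\lambda$ with $\lambda(z)=0$ and $|\varphi-\varphi(z)-\operatorname{Re}\lambda|\le C$ on $B(z,r)$. Apply Cauchy's formula
\[
v(z)=v(z')+\int K\,\dbar(\chi v)
\]
to $v=e^\lambda w^+$, and the conjugate formula to $e^{\bar\lambda}w^-$. Adding and inserting \eqref{split} gives
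\[
w=\mathcal R(D_uw,w|_\Sigma,w|_\Gamma)+\mathcal Sw\quad\text{on }B_{R'+\eta/2}.
\]
Define $\mathcal R$ and $\mathcal S$ to be zero on the rest of $B_R$. Give bounded Borel functions on $B_R$ the norm $\sup e^\varphi|\cdot|$. By Lemma \ref{sampling}, $\|\mathcal S\|\le1/2$ if $\varepsilon_0$ and $\varepsilon$ are small. Also $w-\mathcal R(\dots)-\mathcal Sw$ has norm at most $e^{-s}\sup|w|$. So $(1-\mathcal S)^{-1}\mathcal R$ satisfies both estimates, with the supremum norm on $B_{R'+\eta/4}$ on the left.

To recover the derivatives, apply Cauchy's formula and \eqref{split} on discs of radius comparable to $\rho$, and patch with a partition of unity. This gives an identity $w=\mathcal R'(D_uw)+\mathcal S'w$ on a disc smaller by $1/T$. The operator $\mathcal S'$ is bounded from $L^\infty$ to $C^{0,1/2}$, and from $C^{l,1/2}$ to $C^{l+1,1/2}$ for $l\le3$, in the weighted norms. Define $L_u(h,x,y)$ by applying $v\mapsto\mathcal R'h+\mathcal S'v$ five times to $(1-\mathcal S)^{-1}\mathcal R(h,x,y)$. All these operators are holomorphic in $(u,q)$.
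\end{proof}

\subsection{The nonlinear problem}

Now let the patch of $f$ belong to a configuration and have label $\tau$. The constant $\beta$ is assumed large.

\begin{proposition}\label{model}
Given $a,b_1,\beta$, there are $b$ and $\ell\ge3$ such that the following exist:
\begin{itemize}
\item numbers $\log T\le s_0<\dots<s_{I-1}\le2\beta T$ and integers $n_i$ with
\begin{equation}\label{cheap}
\sum_in_i\log(32\beta T/s_i)\le CT;
\end{equation}
\item a holomorphic family of maps $u(x,y,q):B_2\to X_\C$ with $\|u-f\|_2\le T^{-b_1}$, where $x\in(\C^d)^\Sigma$, $y_i\in\C^{n_i}$ and $q$ range over the polydisc
\[
\mathbb D:\qquad|x-x^0|<T^{-b/10},\quad|y_i|<e^{-s_i/2},\quad|q_j|<T^{-b/10}.
\]
\end{itemize}
The holomorphic map $F=E_q(u):\mathbb D\to H^3(B_2,\C^d)$ satisfies $\|F\|\le e^{\beta T}$. For every $J_p$-holomorphic curve $f'$ having a patch with label $\tau$, there is $y$ with $|y_i|\le e^{-s_i}$ and
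\[
\|F(f'|_\Sigma,y,q^0)\|<e^{-\beta T}/8,
\]
where $q^0$ denotes the selected coordinates of $p_k$.
\end{proposition}

\begin{proof}
We first show that $f'$ is close to $f$. With $P$ belonging to $J_{p'}$, the difference $w=f'-f$ satisfies, by \eqref{tail},
\[
|(1-P(f))\dbar w+P(f)\partial w|\le C|df'|\,(|w|+e^{-T/50}).
\]
Lemma \ref{sampling} holds for $f$ and $f'$ with the same $z'$ and $\chi$. So the contraction in the preceding proof applies, with $R=5$, $R'=4$ and $s=\sqrt T$. The label bounds $w$ by $CT^{-b}$ on $\Sigma\cup\Gamma(1,\sqrt T)$, and hence $|w|\le CT^{-b}$ on $B_4$. Interpolation with \eqref{rho} gives $\|w\|_3\le T^{-b/4}$.

Put $s_i=(3/2)^i\,\frac b4\log T$, and let $I\le3\log T$ be minimal with $s_I\ge2\beta T$. Choose radii decreasing from $3$ to $2$ with gaps $\eta_i$ proportional to $(s_i/s_I)^{1/4}$. The lattice $\Gamma_i=\Gamma(\eta_i,s_i)$ has at most $C\sqrt{s_iT}$ points, which gives \eqref{cheap} for $y_i\in(\C^d)^{\Gamma_i}$. On the successive discs use Lemma \ref{linear} with $s=s_i$ to define
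\[
u_0=f,\qquad u_{i+1}=u_i+L_{u_i}\bigl(-E_q(u_i),\,x-u_i|_\Sigma,\,y_i\bigr),
\]
and put $u=\mathrm{pr}\circ u_I$.

Let $d_i=\|u_i-f\|$. Applying the second estimate of Lemma \ref{linear} to $f-u_i$ gives
\[
d_{i+1}\le Cd_i+T^C\bigl(d_i^2+\|E_q(f)\|'\bigr)+C\bigl|x-f|_\Sigma\bigr|+C|y_i| .
\]
On $\mathbb D$ the inhomogeneous terms are at most $T^{C-b/10}$. Since $C^I\le T^{C'}$, all $d_i$ are at most $T^{C''-b/10}$, with $C''$ independent of $b$. For large $b$ the iteration is therefore defined and holomorphic on $\mathbb D$, and $\|u-f\|_2\le T^{-b_1}$. The bound on $F$ follows, because $\|\cdot\|_{H^3}\le e^{CT}\|\cdot\|'_2$.

Choose $\ell\ge3$ with $M^\ell\ge300\beta$. By \eqref{tail}, $\|E_{q^0}(f')\|'\le Ce^{-2s_I}$. Take $x=f'|_\Sigma$, $q=q^0$, and inductively $y_i=(f'-u_i)|_{\Gamma_i}$. If $\|f'-u_i\|\le e^{-s_i}$, then Lemma \ref{linear} applied to $f'-u_i$ gives
\[
\|f'-u_{i+1}\|\le T^Ce^{-2s_i}\le e^{-s_{i+1}}.
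\]
The hypothesis holds for $i=0$. So $\|f'-u\|_2\le Ce^{-2\beta T}$, which gives the last claim.
\end{proof}

\section{Analytic polyhedra and their mass}\label{S5}

We use the Monge-Amp\`ere operator of Bedford and Taylor \cite{BT}, normalised by $dd^c\log|z|=\delta_0$.

\begin{defn}
A \emph{polyhedron of height $t$} consists of an open set $\Omega\subset\C^n$ and finitely many \emph{terms} $c_i\log\|h_i\|$. Here $c_i>0$, and $h_i$ is a holomorphic map from $\Omega$ to a Hilbert space. For each coordinate, some $h_i$ is required to be a nonconstant affine function of that coordinate alone. With
\[
\psi=\max\bigl(0,\max_ic_i\log\|h_i\|\bigr),
\]
the set $\{\psi\le t\}$ is required to be compact. The \emph{mass} is $\int_{\{\psi<t\}}(dd^c\psi)^n$. The \emph{slope} of a coordinate is the least $c_i$ for which $h_i$ depends on it. A point is \emph{captured} if $\|h_i\|<1/8$ there for all $i$.
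\end{defn}

Lowering the height does not increase the mass. By Stokes' theorem, the mass is unchanged if $\psi$ is replaced by a continuous plurisubharmonic function that agrees with it off a compact subset of $\{\psi<t\}$.

The product of polyhedra of equal height carries all the terms of the factors. \emph{Its mass is the product of their masses.} Indeed, let $v_1,v_2$ be bounded plurisubharmonic functions on hyperconvex domains $\Omega_i\subset\C^{n_i}$, with zero boundary values and finite mass. Then, by \cite{Wik,ACP},
\[
\int_{\Omega_1\times\Omega_2}\bigl(dd^c\max(v_1,v_2)\bigr)^{n_1+n_2}=\int_{\Omega_1}(dd^cv_1)^{n_1}\int_{\Omega_2}(dd^cv_2)^{n_2}.
\]
This applies to the functions $\psi-t$ on the components of $\{\psi<t\}$.

\begin{lemma}\label{lower}
If a polyhedron with slopes $\sigma_1,\dots,\sigma_n$ captures a point, then its mass is at least $\prod_j(\sigma_j/2)$.
\end{lemma}

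\begin{proof}
Let the point be $0$. Define
\[
g_i=\begin{cases}\frac12\log\bigl(\|h_i-h_i(0)\|/2\bigr)&\text{where }\|h_i\|\le1/4,\\[2pt]
\max\bigl(\log\|h_i\|,\ \frac12\log(\|h_i-h_i(0)\|/2)\bigr)&\text{where }\|h_i\|\ge1/4.\end{cases}
\]
Since $\|h_i(0)\|<1/8$, this function is plurisubharmonic. It equals $\log\|h_i\|$ where $\|h_i\|\ge1$ and is negative elsewhere. So $\tilde\psi=\max_ic_ig_i$ agrees with $\psi$ on $\{\psi>0\}$, and its only pole is at $0$. Thus it has the same total mass as $\psi$. Near $0$,
\[
\tilde\psi\le\max_j\frac{\sigma_j}2\log|z_j|+O(1).
\]
By Demailly's comparison theorem \cite{Dem}, the more singular of two plurisubharmonic functions with an isolated pole has at least as much Monge-Amp\`ere mass at the pole. The right-hand side has mass $\prod_j(\sigma_j/2)$.
\end{proof}

The next lemma takes the place of Sard's theorem.

\begin{lemma}\label{wells}
There is a number $C_\Lambda$ with the following property. Consider a polyhedron of height $t$ with $q\in\C^\Lambda$ among its coordinates. Suppose that on $\{\psi<t\}$ there is a smooth function $0\le\Phi\le3$ with $dd^c\Phi\ge C_\Lambda\delta^{-2}dd^c|q|^2$. For $q^0\in100\delta\Z^\Lambda$, add the term $\frac t{12}\log(|q-q^0|/\delta)$ and lower the height to $t/12$. Then the sum over $q^0$ of the resulting masses is at most the original mass.
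\end{lemma}

\begin{proof}
Choose $0\le\theta(q)\le1$ equal to $1$ within distance $3\delta$ of the lattice, equal to $0$ beyond distance $10\delta$, and with Hessian $O(\delta^{-2})$. For large $C_\Lambda$ the function $g=\frac t{12}(\Phi+3-6\theta)$ is plurisubharmonic. Define
\[
\Psi=\max\Bigl(\psi,\ g,\ \frac t{12}\log\frac{|q-q^0|}\delta\Bigr)\quad\text{where }|q-q^0|<15\delta,
\]
and $\Psi=\max(\psi,g)$ elsewhere. Since $\log15<3$, $\Psi$ is continuous and plurisubharmonic. It equals $\psi$ where $\psi>t/2$, so it has the original mass.

The new sublevel sets lie in the disjoint sets $\{|q-q^0|<3\delta\}$. There $g\le0$, so $\Psi$ is the function of the corresponding new polyhedron.
\end{proof}

\section{Definition of the weights and outline of the main theorem}\label{S6}

\subsection{Statements of the main results}

The first result says that, along approximate solutions, $\Lambda$ of the perturbation parameters can hardly move.

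\begin{proposition}\label{obstruction}
There are $a,b_1,\beta$ such that for every $\Lambda$, for $\U$ small and $k_0$ large, the following holds. For every $J_{p'}$-holomorphic curve $f$ with a patch of level $k$, one can select $\Lambda$ indices in $I_k$ with this property. Let $p$ agree with $p'$ below level $k$, and suppose that $q\in\C^\Lambda$ and $u:B_2\to X_\C$ satisfy
\[
|q|\le e^{-T/45},\qquad\|u-f\|_2\le T^{-b_1},\qquad\|E_q(u)\|_{H^3}\le e^{-\beta T/2}.
\]
If $(\xi,\dot q)$ is a first order variation of $(u,q)$, and $\dot E$ the induced variation of $E_q(u)$, then
\[
|\dot q|\le e^{-T/10}\sup|\xi|+e^{\beta T/4}\|\dot E\|_{H^3}.
\]
\end{proposition}

Given $p$, call a label $\tau$ of level $k$ \emph{realised} if it occurs in a configuration of a $J_{p'}$-holomorphic curve, for some $p'$ that agrees with $p$ below level $k$. Its children are then realised too. For each realised label choose one such reference curve $f$, and indices as in Proposition \ref{obstruction}. Make these choices depend only on $\tau$ and $(p_j)_{j<k}$.

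\begin{construction}\label{weights}
Put $t_k=100^{-k}$ and $c_k=t_{k-1}/(4\beta T_k)$, so that $c_k/2\ge T_k^{-3}$. By induction on $k$ we attach to each realised label $\tau$ of level $k$ a polyhedron $\Pi(\tau)$ of height $t_k$. It has $d$ \emph{sample coordinates} for each sample square, and \emph{auxiliary coordinates} $y,q$ for each patch. Write $t=t_{k-1}$ and $T=T_k$.
\begin{enumerate}[1.]
\item Lower the polyhedra of the children to height $t$ and take their product. Adjoin the remaining sample coordinates and the coordinates $y,q$ of Proposition \ref{model}. For each new scalar coordinate add the respective term
\[
\log\frac{2^m|x-x^0|}{16},\qquad\frac{4t}{s_i}\log\frac{e^{s_i}|y_i|}{16},\qquad\log\frac{e^{T/40}|q|}{16}.
\]
On $\{\psi\le t\}$, the arguments of $F$ lie in the polydisc concentric with $\mathbb D$ of half its size. Restrict $\Omega$ so that they lie in $\mathbb D$.
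\item Add the term $c_k\log(e^{\beta T}\|F\|)$, and lower the height to $t/8$.
\item Add the term $\frac t{96}\log(|q-q^0|/\delta_k)$, where $q^0$ denotes the selected coordinates of $p_k$, and lower the height to $t_k$.
\end{enumerate}
The \emph{weight} $w(\tau)$ is the mass of $\Pi(\tau)$, divided by one factor $c_j/2$ for each auxiliary coordinate belonging to a patch of level $j$.
\end{construction}

The polyhedron $\Pi(\tau)$ depends only on $(p_j)_{j<k+\ell}$. So the polyhedra of the children depend only on $(p_j)_{j<k}$.

\begin{proposition}\label{upper}
For large $\Lambda$ and $k_0$ there is a $p$ such that every label $\tau$, in every configuration of a $J_p$-holomorphic curve, satisfies
\[
\Lambda\,G(\tau)\le C\bigl(|\tau|+m\,n(\tau)\bigr).
\]
\end{proposition}

\begin{proposition}\label{many}
There is an $M\ge100$ such that, for all $\ell\ge3$ and all $k_0$, every curve has a translate that admits a configuration with
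\[
\sum_\tau\bigl(|\tau|+m\,n(\tau)\bigr)\le C\sum_\tau G(\tau).
\]
The sums run over the labels of the maximal patches. The constant depends on $b$ and $\ell$, but not on $k_0$ or the curve.
\end{proposition}

\subsection{The proof of Theorem \ref{main}}

\begin{enumerate}[Step 1)]
\item Hyperbolicity is an open condition by \cite{KO}, and structures $J_*$ as in Section \ref{S2} are dense. So it suffices to approximate $J_*$ by hyperbolic structures.
\item Choose $M$ by Proposition \ref{many}, then $a,b_1,\beta$ by Proposition \ref{obstruction}, then $b,\ell$ by Proposition \ref{model}. This fixes the constants in Propositions \ref{upper} and \ref{many}. Take $\Lambda$ large, and larger than their product. Shrink $\U$ accordingly.
\item Choose an analytic $J_0\in\U$ close to $J_*$, a large $k_0$, and $p$ as in Proposition \ref{upper}. Then $J_p\in\J$ is as close to $J_*$ as we wish.
\item If $J_p$ were not hyperbolic, it would have an entire curve with bounded derivative \cite{KO}. The configuration of Proposition \ref{many} would then contradict Proposition \ref{upper}. \qed
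\end{enumerate}

\section{Details of the proofs of the main results}\label{S7}

\subsection{Selection of the perturbations}\label{selection}

This subsection and the next two prove Proposition \ref{obstruction}. We assume $a\ge1000$ and $b_1\ge2a$. Constants $C,c$ in them do not depend on $a$, $b_1$ or $\beta$. For $1\le R\le3/2$, let $g(z,\zeta)\ge0$ be the Green function of $B_R$, with singularity $-\log|z-\zeta|$.

Take $w$ from (P2), and $t\le1/64$ with $s(w,t)=T/2$. For $z\in B(w,2t)$ and $\zeta\in B(w,1/64)$ we have $g(z,\zeta)\ge-\log\bigl(64\max(t,|\zeta-w|)\bigr)$. Hence
\begin{equation}\label{deep}
\int g(z,\cdot)\,d\mu\ge s(w,1/64)-s(w,t)\ge T/2\qquad\text{for }z\in B(w,2t).
\end{equation}
Somewhere in $B(w,t)$ we have $|df|\ge c\sqrt T/t$. Let $R_0$ belong to a number $A$, fixed below, as in Lemma \ref{spread}. Hofer's lemma \cite[Lemma 4.6.4]{MS} gives a point $z_0$ such that, with $r_0=R_0/|df(z_0)|$,
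\[
B(z_0,4r_0)\subset B(w,2t),\qquad|df|\le2|df(z_0)|\ \text{ on }B(z_0,4r_0).
\]
It follows that $\rho\ge r_0/T^2$ on $B(z_0,3r_0)$. By \eqref{rho}, also $\rho(z_0)\le Cr_0$.

By Lemma \ref{spread}, $f(B(z_0,r_0))$ contains $AT^8$ points with mutual distances at least $T^{-4}$. We discard those that lie near almost critical values. By \eqref{rho}, $B_2$ is covered by $CT^7$ discs $B(z,T^{-2}\rho(z))$. If such a disc meets $\{\rho|df|\le T^{-2}\}$, then its image has diameter at most $CT^{-4}$. So, after discarding $CT^7$ points, each remaining point $x$ satisfies
\begin{equation}\label{regular}
\rho|df|>T^{-2}\quad\text{on }B_2\cap f^{-1}(B(x,T^{-4})).
\end{equation}

For such an $x$, choose a maximal set $\mathcal Z(x)\subset B_2\cap f^{-1}(B(x,3T^{1-a}))$ for which the discs $B(z,cT^{-2}\rho(z))$ are disjoint. Include in it a preimage of $x$ in $B(z_0,r_0)$, called its \emph{base point}. Take $c$ so small that, on ten times such a disc, $df$ differs from $df(z)$ by at most a tenth of the least singular value of $df(z)$. This has two consequences.
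\begin{itemize}
\item The set $B_2\cap f^{-1}(B(x,3T^{1-a}))$ is covered by the discs $D'_z=B(z,T^{5-a}\rho(z))$ with $z\in\mathcal Z(x)$.
\item Each disc $B(z,cT^{-2}\rho(z))$ has a subset of measure $\mu\ge c'T^{-8}$ that is mapped into $B(x,T^{-4}/2)$. These subsets are disjoint for all $x$ and $z$.
\end{itemize}
Put
\[
V(\zeta)=1+\log^+\frac1{|\zeta-z_0|+r_0}+\sqrt T\cdot1_{B(z_0,3r_0)}(\zeta).
\]
By (P1), $\int_{B_3}V\,d\mu\le CT$, and this remains true with $4r_0$ in place of $3r_0$. Therefore $\sum_x\sum_{z\in\mathcal Z(x)}V(z)\le CT^9$. Let $A$ be a large multiple of $\Lambda$. Then there are $\Lambda$ points $x_j$ such that $\mathcal Z=\bigcup_j\mathcal Z(x_j)$ satisfies
\begin{equation}\label{sparse}
\sum_{z\in\mathcal Z}V(z)\le T/100 .
\end{equation}
In particular $\mathcal Z$ has at most $T$ points. Each $z\in\mathcal Z$ has distance at least $cT^{-4}\rho(z)$ from the others.

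For $z\in\mathcal Z$ let $v=\partial f(z)/|\partial f(z)|$, and consider the functional $H\mapsto v\wedge[J_{p'},H]\bar v$ on $\mathfrak h$. Its norm is at least $c$, because a variation of $J$, compatible or not, can send a given nonzero vector to any vector \cite[Lemma 3.2.2]{MS}. So it is smaller than $2T^{-2}$ only on a set of measure $O(T^{-2})$ in the unit ball. Hence there is an $H$ in the net on which all these functionals have modulus at least $T^{-2}$.

We select the indices $(x_j',H)$, where $x'_j$ is a net point within $T^{-a}$ of $x_j$, and write $\gamma_j=\gamma_{x'_j}$.

\subsection{A weighted maximum principle}

Put $d_z=T^{-a/10}\rho(z)$ and $D_z=B(z,d_z)$. There are at most $CT^2$ heavy squares and at most $T$ points in $\mathcal Z$. So we can choose $R\in[1,3/2]$ such that $\partial B_R$ misses all $D_z$ and the set $\{\rho<T^{-3}\}$. Discard the points of $\mathcal Z$ outside $B_R$. On $B_R$ put
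\[
\phi=\int g(\cdot,\zeta)\Bigl(\tfrac12\,d\mu-T^{-5}\rho^{-2}\,dA\Bigr)(\zeta),\qquad
W=\exp\Bigl(\phi-3\sum_{z\in\mathcal Z}g(\cdot,z)\Bigr).
\]
By \eqref{rho}, the second part of $\phi$ has size at most $1$, and $|d\phi|\le CT/\rho$. By (P1), $W\le e^{CT}$. On the boundary $W=1$. The separation of the points of $\mathcal Z$ shows that on $D_z$ the function $W$ is comparable to $W_z\,(|\cdot-z|/d_z)^3$, where $W_z=\min_{\partial D_z}W$.

If $z$ is a base point and $\zeta\in\partial D_z$, then $g(\zeta,z')\le2V(z')$ for all $z'\in\mathcal Z$. For $z'\in B(z_0,3r_0)$ this uses the term $\sqrt T$ in $V$. So \eqref{deep} and \eqref{sparse} give
\begin{equation}\label{big}
W_z\ge e^{T/6}\quad\text{at every base point.}
\end{equation}

The line bundle $\bigwedge^2T^+$ of $J_{p'}$ has first Chern class $-[\kappa]$. Give it a unitary connection $\nabla$ with curvature $2\pi i\kappa$, uniformly over $\U$.

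\begin{lemma}\label{maximum}
Let $\sigma$ be a $C^1$-section of $f^*\bigwedge^2T^+$ on $\overline{B_R}$, and let $Y>0$. If $|\sigma|\le Y$ on $\partial B_R$ and
\[
|\nabla_{\bar z}\sigma|\le C|df||\sigma|+\frac Y{\rho W},
\]
then $W|\sigma|\le T^{C'}Y$.
\end{lemma}

\begin{proof}
Put $v=\log\bigl(W|\sigma|/(T^3Y)\bigr)$. The set $\{v\ge0\}$ is compact in $B_R$ and avoids the zeros of $W$ and $\sigma$. Near it put $\vartheta=\operatorname{Im}(\nabla\sigma/\sigma)+*d\log W$. Then
\[
d\vartheta=2\pi\mu+\Delta\phi\,dA=\pi\mu+2\pi T^{-5}\rho^{-2}dA=:\Theta .
\]
On $\{v>0\}$ the hypothesis gives
\[
|\vartheta-*dv|^2dA\le C\bigl(|df|+T^{-3}\rho^{-1}\bigr)^2dA\le C\Theta,
\]
and hence $dv\wedge\vartheta\ge-C\Theta$. For $\alpha>0$, Stokes' theorem gives
\[
0=\int d\bigl((e^{\alpha v}-1)_+\vartheta\bigr)\ge\int_{\{v>0\}}\bigl((1-C\alpha)e^{\alpha v}-1\bigr)\Theta .
\]
For a small constant $\alpha$ we obtain $\int_{\{v>0\}}e^{\alpha v}\Theta\le2\int\Theta\le CT$.

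Let $U=\max W|\sigma|$ be attained at $z$, and assume $U\ge T^4Y$. Put $B=B(z,T^{-2}\rho(z))$, and use on $B$ a unitary frame with connection form $O(1/\rho)$. Multiply $\sigma$ by $e^\phi$ and by the cube of the Blaschke product of $\mathcal Z$. This gives a function of modulus $W|\sigma|$ whose $\dbar$-derivative is at most $CTU/\rho$. On $B\cap B_R$ it therefore differs by $O(U/T)$ from a holomorphic function $h$.

The function $(|h|-U/4)_+$, extended by zero outside $B_R$, is subharmonic on $B$. By the mean value inequality, $W|\sigma|\ge U/5$ on a fixed fraction of $B$. This set has $\Theta$-measure at least $cT^{-9}$. So $\bigl(U/(5T^3Y)\bigr)^\alpha\le CT^{10}$.
\end{proof}

\subsection{The normal component of a variation}

Let $J$ be the complexified structure that defines $E_q$. Choose a holomorphic connection $\nabla^J$ that preserves $T^\pm$ and whose torsion $\mathrm{Tor}$ vanishes on $T^+\times T^-$. For example, take $\nabla^J_{v^\mp}w^\pm=\pi^\pm[v^\mp,w^\pm]$, and in the remaining directions take $\pi^\pm$ of a fixed analytic connection. Put
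\[
u_+=\pi^+\partial u,\qquad u_-=\pi^-\dbar u,\qquad\sigma^\pm=u_\pm\wedge\pi^\pm\xi,
\]
and, with a sufficiently large $C$,
\[
\err=e^{CT}\bigl(\|\dot E\|_{H^3}+e^{-\beta T/2}(\sup|\xi|+|\dot q|)\bigr).
\]
The differences $\partial u-u_+$ and $\dbar u-u_-$ are the components of $E_q(u)$. Applying $\pi^+$ to the identity $\nabla^J_{\bar z}\partial u-\nabla^J_z\dbar u=\mathrm{Tor}(\dbar u,\partial u)$ thus gives $|\nabla^J_{\bar z}u_+|\le e^{CT}\|E_q(u)\|_{H^3}$. The covariant variation of $\pi^+\dbar u$ is
\[
\nabla^J_{\bar z}\pi^+\xi+\pi^+\mathrm{Tor}(\xi,\dbar u)-\tfrac i2\dot J\,\dbar u,
\qquad\dot J=\sum_j\dot q_j\gamma_j\bigl([J,H]+O(e^{-T/50})\bigr).
\]
Taking the wedge product with $u_+$ yields
\begin{equation}\label{sigma}
\nabla^J_{\bar z}\sigma^+=u_+\wedge\pi^+\mathrm{Tor}(\sigma^-)+S^++O(\err),\qquad S^+=\tfrac i2\,u_+\wedge\dot Ju_- .
\end{equation}
The symmetric equation holds for $\nabla^J_z\sigma^-$, with a source $S^-$. Off the discs $D'_z$ with $z\in\mathcal Z(x_j)$ we have $|\gamma_j(u)|\le e^{-T^2}$. We include these tails in $\err$. Then $S=(S^+,S^-)$ is supported in the discs $D'_z$, and on each of them only one index $j$ contributes.

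Identify the bundles $u^*\bigwedge^2T^\pm$ with those of $(f,J_{p'})$ by the ambient projections. This changes connection forms and coefficients by $O(T^{-b_1}/\rho)$. For $(f,J_{p'})$, the homogeneous parts of the two equations are complex conjugate to each other. So they decouple for the sections $\sigma_{1,2}=\sigma^+\pm\overline{\sigma^-}$. With $|\sigma|=|\sigma_1|+|\sigma_2|$ we obtain
\begin{equation}\label{decoupled}
|\nabla_{\bar z}\sigma_i|\le C|df||\sigma_i|+C\bigl(T^{-b_1}\rho^{-1}|\sigma|+|S|+\err\bigr),\qquad i=1,2 .
\end{equation}
The first term on the right also absorbs the change from $\nabla^J$ to $\nabla$. Put $U=\max_{B_R}W|\sigma|$.

Next we show that each source acts like a pole. For $z\in\mathcal Z(x_j)$ put
\[
\nu_z=|\dot q_j|\,\rho(z)^{-2}\int_{D'_z}\gamma_j(f).
\]
Use on $D_z$ a frame with connection form $O(1/\rho)$. On $D'_z$ we have $\gamma_j(u)/\gamma_j(f)=1+o(1)$. By \eqref{regular} and the choice of $H$, the remaining factor of $S^+$ has modulus at least $cT^{-6}\rho^{-2}$, and it is constant up to a factor $1+o(1)$. Also $\gamma_j(f)$ changes by a bounded factor over distances $T^{-a-5}\rho$. Hence
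\begin{equation}\label{source}
\int_{D_z}|S|\le C\nu_z,\qquad\Bigl|\int_{D_z}S^+\Bigr|\ge T^{-7}\nu_z,\qquad\sup_{D_z}|S|\le CT^{2a+10}\rho(z)^{-2}\nu_z .
\end{equation}
Cauchy's formula, \eqref{decoupled} and $d_z\ll\rho(z)$ give
\[
\int_{D_z}|\sigma|\le Cd_z\Bigl(d_z\sup_{\partial D_z}|\sigma|+\nu_z+\err\Bigr).
\]
Integrating \eqref{sigma} over $D_z$ then gives
\[
T^{-7}\nu_z\le C\Bigl(d_z\sup_{\partial D_z}|\sigma|+T^{-a/10}\nu_z+\err\Bigr),
\]
and therefore
\begin{equation}\label{residue}
\nu_z\le T^8\bigl(d_zU/W_z+\err\bigr).
\end{equation}

On $D'_z$ we have $W\le CT^{15-27a/10}W_z$. Together with \eqref{source} and \eqref{residue}, this gives
\[
\rho W|S|\le T^{34-7a/10}U+e^{CT}\err .
\]
On $\partial B_R$ we have $|\sigma|\le CT^3\sup|\xi|$. So Lemma \ref{maximum}, applied to $\sigma_1$ and $\sigma_2$, shows that
\[
U\le T^C\Bigl(\sup|\xi|+\bigl(T^{-b_1}+T^{34-7a/10}\bigr)U+e^{CT}\err\Bigr).
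\]
Fix $a$, and then $b_1$, so large that the terms in $U$ on the right can be absorbed. Then $U\le T^C\sup|\xi|+e^{CT}\err$.

At the base point $z$ of $x_j$ we have $\nu_z\ge cT^{-2a}|\dot q_j|$. So \eqref{big} and \eqref{residue} give
\[
|\dot q|\le e^{-T/8}\sup|\xi|+e^{CT}\bigl(\|\dot E\|_{H^3}+e^{-\beta T/2}(\sup|\xi|+|\dot q|)\bigr).
\]
Any $\beta\ge8(C+1)$ proves Proposition \ref{obstruction}. \qed

\subsection{The choice of the perturbation}

We prove Proposition \ref{upper}.

\emph{A lower bound for the weights.} Let $\tau$ be a label of level $k$ in a configuration of a $J_p$-holomorphic curve. By Proposition \ref{model} and induction, $\Pi(\tau)$ captures a point whose sample coordinates are the values of this curve. Sample coordinates have slope at least $c_k$. The auxiliary coordinates of a patch of level $j$ occur in no term of any other patch, so they have slope at least $c_j$. Lemma \ref{lower} gives
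\begin{equation}\label{wlower}
w(\tau)\ge(c_k/2)^{d\,n(\tau)}\ge e^{-Cm\,n(\tau)} .
\end{equation}

\emph{An upper bound on average.} Let all coordinates of $p$ be independent and uniformly distributed. Fix a realised label $\tau$ of level $k$ with children $\tau_i$. Fix all coordinates of $p$ except the selected ones $q^0$. The first two steps of Construction \ref{weights} do not depend on $q^0$.

After step 1, the mass is at most the product of the masses of the children, times $\prod_i(4t/s_i)^{n_i}$. The term added in step 2 is at most $t/2$, so that step does not increase the mass. After it, $\|F\|\le e^{-\beta T/2}$ on the sublevel set.

Let $\Phi$ be the sum of $e^{\beta T}\|F\|^2$ and the mean square of those coordinates $x-x^0$ and $y$ on which $F$ depends, each divided by its radius in $\mathbb D$. Then $0\le\Phi\le2$. There are at most $CT$ such coordinates. So if a tangent vector has length at most $1$ for the Levi form of $\Phi$, then $\|\dot F\|\le e^{-\beta T/2}$, and the Schwarz lemma on $\mathbb D$ gives
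\[
\sup|\xi|\le C\bigl(\sqrt T+T^{b/10}|\dot q|\bigr).
\]
Proposition \ref{obstruction} now gives $|\dot q|\le e^{-T/11}$, which is much smaller than $\delta_k$. Thus Lemma \ref{wells} applies to step 3.

There are at least $e^{\Lambda T/50}$ values of $q^0$. Using \eqref{cheap} and $(2/c_k)^\Lambda\le e^T$, we find
\begin{equation}\label{wupper}
\mathbb E\bigl[w(\tau)\,\big|\,(p_j)_{j<k}\bigr]\le e^{CT_k-\Lambda T_k/50}\prod_iw(\tau_i).
\end{equation}

\emph{Summation over labels.} For a small constant $c_0$ put
\[
Z_k=\sum_{\tau\text{ realised, of level }k}c_0^{|\tau|}\,2^{-(d+1)m\,n(\tau)}\,e^{\Lambda G(\tau)/100}\,w(\tau).
\]
Suppose that $\sum_{j\le k-\ell}Z_j\le1$. This condition depends only on $(p_j)_{j<k}$.

Apart from its own patch mark, a label of level $k$ is a tree of \emph{ordinary} vertices, meaning vertices outside its children. Each ordinary vertex has four slots. A slot is empty, or holds an ordinary vertex, or holds a child. Give an ordinary vertex the factor $c_0$, and in addition $2^{-(d+1)m}$ if it is a sample square. The sum of these factors over all possible marks is at most $Cc_0$. Give a child its summand in $Z_j$.

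Let $Y_h$ be the sum of the products of these factors over all trees of depth at most $h$. Then $Y_{h+1}\le Cc_0(2+Y_h)^4$. For small $c_0$ this gives $Y_h\le1$ for all $h$. There are at most $e^{T_k}$ patch marks, so for large $\Lambda$ the estimate \eqref{wupper} gives
\[
\mathbb E\bigl[Z_k\,\big|\,(p_j)_{j<k}\bigr]\le e^{CT_k-\Lambda T_k/100}\le e^{-2T_k}.
\]
By Markov's inequality, the probability that $k$ is the first level with $Z_k>e^{-T_k}$ is at most $e^{-T_k}$. Since $\sum_ke^{-T_k}<1$, there is a $p$ with $Z_k\le1$ for all $k$. For this $p$, every summand of every $Z_k$ is at most $1$. Taking logarithms and using \eqref{wlower} proves Proposition \ref{upper}. \qed

\subsection{Every curve has many patches}

We prove Proposition \ref{many}. Let $f$ be a curve and let $R$ be a power of two, which will be taken very large. A \emph{pair} $(w,r)$ consists of a point $w\in\C$ and a power of two $r\le R$ with $\mu(B(w,2r))\ge\varepsilon_0$. We measure sets of pairs by $\mu$ in $w$ and by counting in $r$.

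For a disc $B$ let $I(B)$ be the measure of the set of pairs with $w\in B$. Since $df$ is bounded, $I(B)$ is bounded over discs of radius $R$. Choose such a disc $B$ for which $I=I(B)$ is at least half the supremum. Put
\[
A=\sup_w\mu(B(w,R)),\qquad S_*=\sup_ws(w,R).
\]
Then $A\le CS_*$, and $S_*\to\infty$ as $R\to\infty$. We need three estimates.
\begin{enumerate}[i)]
\item The $CR$-neighbourhood of $B$ contains at most $C'I$ heavy squares. Indeed, each point of a heavy square of side $r\le R$ forms a pair with $r$.
\item $I\ge cA\log A-CA$. Indeed, the points of a disc of radius $R$ that do not form a pair with $2^{-j}R$ have measure at most $C4^j\varepsilon_0$.
\item $I\ge cS_*-C$. Indeed, $s(w,R)\le\sum_{r\le R}\mu(B(w,r))$. The terms of size at least $\varepsilon_0$ are counted in $I(B(w,R))$. The others sum to at most $C$, by the mean value inequality.
\end{enumerate}
Use ii) if $S_*<A^2$ and iii) otherwise. For large $R$ this gives
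\begin{equation}\label{entropy}
A\log S_*\le C_1I,
\end{equation}
where $C_1$ does not depend on $M$.

Put $S(w,r)=\sup_{|w'-w|\le r}s(w',r)$. This is increasing in $r$, and is at most $CS_*$ for $r\le2^{12}R$. Call a pair \emph{regular} if
\[
S(w,r)\ge T_{k_0},\qquad S(w,2^{12}r)\le M\,S(w,r).
\]
If $(w,r)$ is a pair, then $S(w,2^jr)\ge(j-1)\varepsilon_0\log2$. So for fixed $w$, the first condition fails for a number of pairs that is bounded independently of $R$. Among the other pairs, the second fails at most $12\log(CS_*)/\log M$ times. By \eqref{entropy} we can fix $M$, depending only on $C_1$, such that for large $R$ the regular pairs with $w\in B$ have measure at least $I/2$. From now on we consider only these pairs.

Give such a pair the level $k$ with $T_k\le S(w,r)<T_{k+1}$. In each level choose greedily, in order of increasing $r$, a maximal family of pairs $(w_i,r_i)$ with $|w_i-w_j|>2^{11}\max(r_i,r_j)$. Every pair $(w,r)$ of that level can be assigned to an $i$ with $|w-w_i|\le2^{11}r$. Let $(\bar w,\bar r)$ be a pair of largest radius assigned to $i$. Then the pairs assigned to $i$ have measure at most
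\[
\sum_{r\le\bar r}\mu(B(w_i,2^{11}r))\le2s(w_i,2^{12}\bar r)\le2S(\bar w,2^{12}\bar r)\le2M^2T_k .
\]
So the sum of $T_k$ over all chosen pairs, in all levels, is at least $I/(4M^2)$.

Translate the dyadic grid by a uniformly random vector in $[0,2^{10}R]^2$. With probability $2^{-20}\pi$, the point $w_i$ is within $r_i$ of the centre of a dyadic square of side $2^{10}r_i$. By regularity, this square is then a patch of the level of the pair. So for some translation and some residue class of levels modulo $\ell$, we obtain a family of patches with $\sum T_k\ge cI$.

Patches of the same level in this family are disjoint. If a patch of level $k'$ lies in a patch of level $k$, then (P1) and (P2) give $k'\le k+2$, and so $k'\le k$. With $m=\lceil b\log_2S_*\rceil$ we thus have a configuration, and $\sum_\tau G(\tau)\ge cI$.

All essential squares that generate sample squares in these patches lie within $CR$ of $B$. So $\sum n(\tau)\le CA$, and $m\sum n(\tau)\le CI$ by \eqref{entropy}.

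Patches are heavy, and so are ancestors of heavy squares. A sample square has boundedly many ancestors smaller than its generating square. Each of its other ancestors lies within $C$ times its side of a heavy square of the same size. By i), it follows that $\sum|\tau|\le CI$. This proves Proposition \ref{many}, and completes the proof of Theorem \ref{main}. \qed

\end{document}
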